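\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cL}{\mathcal{L}}

\title[A converse to the convexity estimates]{A converse to the convexity estimates for mean curvature flow with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mean curvature flow; free boundary; limit flows; translating solitons}

\begin{document}

\begin{abstract}
By Edelen's convexity estimates, a type-II limit flow of a mean-convex flow with free boundary reflects to a convex translator. We prove the converse in $\R^3$. There is a single embedded flow, starting from a strictly convex disk, whose first singularity has \emph{every} convex translator as a type-II limit flow, including all the $\Delta$-wings. Its barrier can be taken arbitrarily close to the round sphere. In all dimensions we obtain collapsed limit flows with prescribed backward asymptotics, including eternal flows which do not translate.
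\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the singularity models of mean-convex mean curvature flow with free boundary. Fix a smooth barrier hypersurface $S\subset\R^{n+1}$, $n\ge2$, and a compact hypersurface $\Sigma_0$ with $H>0$ which meets $S$ orthogonally along its boundary. Stahl \cite{Sta96b} showed that $\Sigma_0$ can be moved with velocity $-H\nu$, keeping this boundary condition, for as long as the curvature stays bounded. Write $\Sigma_t$, $t\in[0,T)$, for the maximal flow, and suppose $T<\infty$.

Buckland \cite{Buc05} determined the tangent flows at type-I singularities. For type-II singularities, where $\max H^2(T-t)$ is unbounded, Edelen \cite{Ede16} extended the convexity estimates of Huisken--Sinestrari \cite{HS99} as a step towards a classification. He deduced that type-II limit flows are convex translators after reflection. We ask which convex translators actually occur.

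\begin{definition}
A \emph{limit flow} is a smooth limit of parabolic dilations of $\Sigma_t$ with factors tending to infinity. If it has free boundary in a hyperplane, we identify it with its double. Following Hamilton \cite{Ham95}, we call it a \emph{type-II limit flow} if the singularity is of type II and the dilations are by $H(p_k,t_k)$ about $(p_k,t_k)$, where for some $T_k\uparrow T$
\begin{equation}\label{eqn:hamilton}
H^2(p_k,t_k)(T_k-t_k)\ge(1-o(1))\max_{t\le T_k}\max_{\Sigma_t}H^2\,(T_k-t).
\end{equation}
\end{definition}

The non-flat convex translators in $\R^3$ are the bowl, the Grim plane, and a one-parameter family of $\Delta$-wings interpolating between them \cite{Wan11,SX20,BLT20b,HIMW19}. All but the bowl lie in slabs, and are called \emph{collapsed}.

The existing results point to a short list of models. Collapsed limit flows do not occur for closed embedded mean-convex flows, by White \cite{Whi03}, and the remaining ones were classified by Bamler--Lai \cite{BL25}. Edelen--Haslhofer--Ivaki--Zhu \cite{EHIZ22} extended White's theorem to embedded free boundary flows in mean-convex domains. In general domains, Bao--Haslhofer \cite{BH26a,BH26b} have developed a theory of flow through cylindrical and half-cylindrical singularities. As for examples, the bowl models degenerate neckpinches \cite{AV97}, and the Grim plane models cusps of immersed flows \cite{Ang91,BLL23}. To our knowledge, no other collapsed translator was known to be a singularity model of a compact flow.

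We show that for general barriers nothing can be removed from the list, even if the flow is embedded.

\begin{theorem}\label{thm:surfaces}
Every $C^\infty$ neighborhood of the unit sphere in $\R^3$ contains a barrier $S$ with the following property. There is a strictly convex disk $\Sigma_0$, meeting $S$ orthogonally from the outside, whose flow stays embedded, touches $S$ only along its boundary, and converges to a point of $S$ at its first singular time. Up to rigid motions and scaling, every non-flat convex translator in $\R^3$ is a type-II limit flow of this one flow.
\end{theorem}

Combined with \cite[Corollary 1.3]{Ede16}, this completes the classification in $\R^3$.

\begin{corollary}
The type-II limit flows of compact mean-convex surfaces with free boundary in $\R^3$ are exactly the bowl, the Grim plane, and the $\Delta$-wings.
\end{corollary}

In higher dimensions we describe collapsed solutions by an invariant due to Bourni--Langford--Tinaglia \cite{BLT22}. Write points as $(x,z)\in\R^n\times\R$.

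\begin{definition}
A \emph{slab solution} is a convex ancient flow $\partial\Omega_t$, symmetric under $z\mapsto-z$, with $\bigcup_t\Omega_t=\{|z|<\pi/2\}$. Its \emph{squash-down} is $\lim_{t\to-\infty}\Omega_t/|t|\subset\R^n$. For a nonempty closed set $\Xi\subset S^{n-1}$, put
\[
\Pi(\Xi)=\{x\in\R^n:\xi\cdot x\le1\text{ for all }\xi\in\Xi\}.
\]
\end{definition}

By \cite[Theorem 5.1]{BLT22}, the squash-down of a slab solution with bounded curvature always has the form $\Pi(\Xi)$. For a translator, $\Xi$ lies on a sphere of latitude.

\begin{theorem}\label{thm:main}
Let $n\ge2$. Every $C^\infty$ neighborhood of the unit sphere in $\R^{n+1}$ contains a barrier $S$ with the following property. There is a strictly convex disk $\Sigma_0$, meeting $S$ orthogonally from the outside, whose flow stays embedded, touches $S$ only along its boundary, and converges to a point of $S$ in a type-II singularity. For every nonempty closed $\Xi\subset S^{n-1}$ lying in an open hemisphere, the following hold up to rigid motions and scaling.
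\begin{enumerate}
\item Some limit flow is an eternal slab solution with squash-down $\Pi(\Xi)$.
\item Suppose $\Xi\subset\{\xi\cdot e=\cos\alpha\}$, where $|e|=1$ and $0\le\alpha<\pi/2$, and suppose $e\cos\alpha$ lies in the relative interior of $\conv\Xi$. Then this solution can be taken to be a translator of speed $\sec\alpha$ and a type-II limit flow.
\end{enumerate}
\end{theorem}

\begin{remark}
For $n\ge3$ the type-II limit flows therefore form an infinite-dimensional family. If $\Xi$ contains $n+1$ affinely independent points, the limit flow in (1) is eternal but does not translate. Such solutions were first constructed in \cite{BLT22}; here they arise at a singularity. Since the Grim hyperplane is a limit flow, our flow satisfies no estimate of the form $|\nabla A|\le CH^2+C$.
\end{remark}

\begin{remark}
Inside the round sphere a convex disk shrinks to a round half-point \cite{Sta96a,Ede16}. Our flow lies on the other side of its barrier, so it does not conflict with this result or with \cite{EHIZ22}. The barrier is smooth, but we do not claim that it can be taken round or analytic. For $n\ge3$ we prescribe the squash-down, not the individual solution.
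\end{remark}

Here is the idea of the proof. Our hypersurface bounds a thin film lying on $S$. Where the film has thickness $\pi\lambda/2$, its edge looks like half of a Grim hyperplane and recedes with speed $1/\lambda$. So on large scales the arrival time $U$ of the free boundary solves $|DU|=\lambda$, as in the geometric optics approximation for reaction-diffusion fronts \cite{ES89}. A corner of the front is resolved by a convex ancient solution made of Grim hyperplanes, which is the picture of \cite{BLT22}.

The flow does not feel the part of the barrier which is still covered by the film. We may therefore choose the barrier while the flow is running. We repeatedly divide the thickness by four, correct the accumulated errors, and occasionally insert a lens which focuses the front into a prescribed corner. The thickness decays exponentially while the horizontal scales decay polynomially, so the final barrier is smooth. The film closes up at a point where its top touches the barrier, a degenerate form of the popping described in \cite{Ede20}.

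The main difficulty is to pass from the equation $|DU|=\lambda$ down to the scale of the curvature, and to exclude earlier singularities. For this we follow almost-characteristics through all intermediate scales, and use the convexity estimates at the smallest one.

\section{Convex flows}

We need the estimates of \cite{Ede16} with uniform constants. Let $S_k$ be the $k$-th elementary symmetric function of the principal curvatures.

\begin{proposition}[\cite{Ede16}]\label{prop:edelen}
Let $S$ lie in a sufficiently small $C^{10}$ neighborhood of the unit sphere. Let $\Sigma_0$ be strictly convex, with $H>1$ and area at most $1$. For as long as the flow exists and $t\le1$, we have $H>0$ and
\[
|A|\le C(n)H,\qquad S_k\ge-\eta H^k-C(n,\eta)\qquad(1\le k\le n,\ \eta>0).
\]
\end{proposition}

\begin{proof}
These are Theorems 1.1 and 1.2 of \cite{Ede16}, and we only record what the constants depend on. The barrier enters through bounds for extensions of its normal, second fundamental form and distance function. The time enters through an upper bound. In the first estimate $\Sigma_0$ enters through $\min H$ and $\max|A|/H\le1$. In the second it also enters through its area, and through the initial values of the positive part of the pinching function $(-\tilde Q_{k+1}-\eta\tilde H)/\tilde H^{1-\sigma}$. These values vanish, because the perturbed second fundamental form of a convex hypersurface is positive definite.
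\end{proof}

We will use two explicit comparison functions. For $f=f(x,z,t)$ put
\[
\cL f=\partial_tf-\Delta f+\frac{D^2f(Df,Df)}{|Df|^2}.
\]
If $\cL f>0$ on $\{f=0\}$, then a mean curvature flow lying in $\{f>0\}$ cannot first reach $\{f=0\}$ at an interior point. Define
\begin{align*}
f^+&=|x|+\mu\log\cos(z/\mu)-R-\gamma t,\\
f^-&=\sqrt{|x|^2+R}-\mu\log\cos(z/\mu)-R+\sqrt R+\gamma t .
\end{align*}
The set $\{f^+\le0\}$ is an expanding hole, and $\{f^-\le0\}$ is a shrinking pancake. On the zero sets, direct computation gives
\begin{equation}\label{eqn:comparison}
\cL f^+\ge\frac1\mu-\frac{n-1}R-\gamma,\qquad
\cL f^-\ge\gamma-\frac1\mu-\frac n{\sqrt R}.
\end{equation}

Convex flows are uniquely determined by their initial data, can be approximated by compact convex flows, and have concave arrival time when they are ancient \cite[Section 3]{BLL23}. Using the compact approximations, we always continue a slab solution for as long as it encloses a nonempty open set. Then $\Omega_t=\{v<-t\}$ for a convex function $v$ on the slab, and $H=1/|Dv|$. Put
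\[
\psi=v(\cdot,0),\qquad\psi_\infty(w)=\lim_{L\to\infty}\psi(Lw)/L,\qquad m_\Xi(w)=\max_{\xi\in\Xi}\xi\cdot w .
\]
By convexity, each function $v(\cdot,z)$ has the same recession function $\psi_\infty$. Hence $\psi_\infty\le m_\Xi$ if and only if $D_xv\in\conv\Xi$ throughout the slab. The squash-down is $\{\psi_\infty\le1\}$.

\begin{lemma}\label{lem:gradient}
Suppose a slab solution satisfies $\psi(0)=0$ and $|D\psi|\le1$. Let $\Xi\subset S^{n-1}$ be closed. Suppose that for each $x$ with $\psi(x)\ge0$ there is a $\xi\in\Xi$ such that
\begin{equation}\label{eqn:ray}
\psi(x+\rho\xi)\ge\psi(x)+\rho-C_0\rho^{3/4}\qquad\text{for all }\rho\ge1.
\end{equation}
Then $D_xv\in\conv\Xi$ everywhere.
\end{lemma}

\begin{proof}
If $\psi_\infty(w)>0$, apply \eqref{eqn:ray} with $x=Lw$ and $\rho=L^{6/5}$. Since
\[
\psi(x+\rho\xi)\le|x+\rho\xi|\le\rho+\xi\cdot x+|x|^2/2\rho,
\]
we get $\psi(Lw)\le Lm_\Xi(w)+O(L^{9/10})$. Thus $\psi_\infty\le\max(m_\Xi,0)$.

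Now suppose $m_\Xi(w)=-m<0$. Then $\psi_\infty\le0$ on the ball $B(Lw,Lm)$, so $v(x,z)\le v(0,z)$ for $x$ in this ball. Hence for each $\mu<1$ there is a time, independent of $L$, at which $\Omega_t$ contains $B(Lw,Lm)\times[-\mu\pi/2,\mu\pi/2]$. Compare with $f^-$, centered at $Lw$, with $R=Lm$ and $\gamma=1/\mu+2n/\sqrt R$. This gives $\psi(Lw)\le-\mu Lm+O(\sqrt L)$. Letting $L\to\infty$ and $\mu\to1$, we obtain $\psi_\infty(w)\le-m$.
\end{proof}

\section{Thin films}

We use the scales
\[
\eps_j=4^{-j},\qquad r_j=j^{-20},\qquad\ell_j=r_j-r_{j+1},\qquad a_j=\ell_j/j,
\]
and usually omit the index $j$. They are the thickness of the film, its radius, the distance travelled in one step, and the size of a lens. Write $B(x,\rho)$ for closed balls in $\R^n$, and set
\[
B_k=B(0,r+k\ell/10),\qquad 1\le k\le9 .
\]

Fix a smooth, even, periodic function $b_0$ on $\R^n$ which equals $\sqrt{1-|x|^2}$ for $|x|\le1/2$. If $b-b_0$ is supported in $\{|x|<1/4\}$, let $S_b$ be the unit sphere with its top replaced by the graph of $b$. Fix $\delta_0>0$ so that Proposition \ref{prop:edelen} applies to $S_b$ when $\|b-b_0\|_{C^{10}}\le\delta_0$.

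The initial surface depends on a large integer $J$. In this paragraph $j=J$. Let $\Sigma_0$ be rotationally symmetric, and equal to the graph of $b_0+2\pi\eps$ over $B_5$. Let $\varphi$ be the angle between the normal and the vertical, and let $\varphi_0$ be its value over $\partial B_5$. Continue the profile curve with curvature $1+\sin(\varphi-\varphi_0)/\eps'$, smoothed near $\varphi_0$, until it reaches the sphere. By the intermediate value theorem it does so orthogonally for some $\eps'=(4+o(1))\eps$. The added arc has length $O(\eps|\log\eps|)$. The surface $\Sigma_0$ has principal curvatures at least $1$ and lies below the graph of $b_0+2\pi\eps$. At distance $d$ from its boundary it lies within $C\eps\exp(-cd/\eps)$ of this graph. As $J\to\infty$, its dilations by $1/4\eps$ about a boundary point converge to half of a Grim hyperplane of width $\pi$.

\begin{definition}
Let $j\ge J$ and $\Lambda\ge10$. A \emph{$(j,\Lambda)$-film} consists of even functions $b$ and $\lambda$, an even periodic solution $h(x,t)$ of graphical mean curvature flow on $[t_-,t_*]$, and a smooth embedded flow $\Sigma_t$, $t\in[0,t_*]$. The flow starts from $\Sigma_0$, has free boundary in $S_b$, and otherwise lies outside $S_b$. We require the following.
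\begin{itemize}
\item[(F1)] $b$ and $h(\cdot,t)$ are within $\delta_0$ of $b_0$ in $C^{10}$. Also $t_*\le1$ and $t_*-t_-\le10\eps\ell$.
\item[(F2)] On $B_9$,
\[
|h-b-\pi\lambda/2|\le r\eps,\qquad\eps/\Lambda\le\lambda\le\Lambda\eps,\qquad|D\lambda|\le j\eps/a.
\]
\item[(F3)] $H\le\Lambda/\eps$ and $\nu_z\ge-1/2$ for $t\in[0,t_*]$.
\item[(F4)] For $t\ge t_-$, $\Sigma_t$ lies below the graph of $h$. Either $j=J$, $t_-=0$ and $h(\cdot,0)=b_0+2\pi\eps$; or $t_-\ge\eps\ell$ and $\Sigma_{t_-}$ coincides with the graph of $h$ over $B_9$.
\end{itemize}
\end{definition}

Let $K_t$ be the region between $\Sigma_t$ and $S_b$, and let $D_t\subset\R^n$ be the projection of $K_t\cap S_b$. These compact sets decrease in time, and $D_{t_-}\supset B_5$. For $x\in D_0$ define
\[
U(x)=\sup\{t\le t_*:x\in D_t\},
\]
and put $U=0$ elsewhere. We call $x$ \emph{swept} if $x\in\partial D_{U(x)}$. Since $b$ is even, $|Db|\le Cr$ on $B_9$.

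Throughout, $C$ and $c$ denote positive constants depending only on $n$ and $\Lambda$. All statements about films hold for $j$ sufficiently large depending on $\Lambda$, and $o(1)$ refers to $j\to\infty$. Both are uniform in $J\le j$.

Take a sequence of $(j,\Lambda)$-films with $j\to\infty$, and dilate them by factors comparable to $1/\eps$ about points of $\Sigma_t$ over $B_8$, with $t\ge t_-$. By Proposition \ref{prop:edelen} and (F3) the curvature is bounded. The estimates of \cite{Sta96b} give a subsequence converging, in the pointed sense, to a complete connected immersed flow. Its boundary, if there is one, is a free boundary in $\{z=0\}$. The limit has $S_k\ge0$ for all $k$, and so $A\ge0$. It is ancient unless $j=J$ and it starts at time zero. In that case, if it has boundary, it is half of a Grim hyperplane by uniqueness \cite{CY07}, and we extend it to earlier times.

\begin{lemma}\label{lem:speed}
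For $t\ge t_-$ we have $H\ge c/\eps$ on the part of $\partial\Sigma_t$ over $B_8$. Consequently $\max(U,t_-)$ is $C\eps$-Lipschitz on $B_8$.
\end{lemma}

\begin{proof}
Otherwise some limit has $H=0$ at a boundary point. By the strong maximum principle and $A\ge0$, its double is a hyperplane, which must be vertical. But by (F2) and (F4) it lies in a horizontal slab.
\end{proof}

\begin{lemma}\label{lem:sheet}
Suppose $t\ge t_-$ and $B(x,d)\subset D_t\cap B_7$. Then every point of $\Sigma_t$ over $x$ has height at least $h(x,t)-C\eps\exp(-cd/\eps)$. If $d\ge C\eps$, then over $B(x,\eps)$ the surface $\Sigma_t$ is a single graph of slope at most $1$.
\end{lemma}

\begin{proof}
Put $\rho(t')=d+c_1(t-t')/\eps$ for $t'\in[t_-,t]$. If $c_1$ is small, Lemma \ref{lem:speed} and (F1) give $B(x,\rho(t'))\subset D_{t'}\cap B_8$. On this ball let
\[
\Psi(x',t')=C_1\eps\sum_{i=1}^n\sum_\pm\exp\Big(\frac\kappa\eps\big(\pm\sqrt n\,(x'-x)_i-\rho(t')\big)\Big),\qquad\kappa=\frac{c_1}{2n},
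\]
and let $f=h-\Psi$. Note that $\Psi\ge C_1\eps\exp(\kappa(|x'-x|-\rho)/\eps)$. So for $C_1$ large and $c_1$ small, $f<b$ on the boundary of the ball, and the graph of $f$ lies strictly below $\Sigma_{t_-}$ at time $t_-$. Here we use (F4), and the description of $\Sigma_0$ when $j=J$.

With $g^{ik}(p)=\delta_{ik}-p_ip_k/(1+|p|^2)$, the equation for $h$ and (F1) give
\[
\partial_{t'}f-g^{ik}(Df)D_{ik}f\le\Big(-\frac{\kappa c_1}{\eps^2}+\frac{n\kappa^2}{\eps^2}+\frac C\eps\Big)\Psi<0 .
\]
The flow has no boundary over the open ball, so it st stays above the graph of $f$. Evaluating at $(x,t)$ gives the first claim.

If $d/\eps$ is large, then over $B(x,2\eps)$ the surface lies in a layer much thinner than $\eps$. Since $|A|\le C/\eps$, it consists there of nearly horizontal sheets. Consecutive sheets have opposite normals, so by (F3) there is only one.
\end{proof}

\begin{proposition}\label{prop:blowup}
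Take a sequence of $(j,\Lambda)$-films with $j\to\infty$, and swept points $x_j\in B_6$. Dilate by $1/\lambda(x_j)$ about the boundary point over $x_j$, at time $U(x_j)$. Then a subsequence converges, with multiplicity one and with no other components, to the upper half of a slab solution with $\psi(0)=0$.
\end{proposition}

We call this slab solution a \emph{blow-up at $x_j$}. The convergence holds at all times for which the dilated films are defined, in particular for $t\le0$.

\begin{proof}
When the limit starts at time zero, this follows from the description of $\Sigma_0$. In the other case $(U(x_j)-t_-)/\eps^2\to\infty$, by (F3) and (F4). Consider any pointed limit, based at points a bounded distance from the origin. It is ancient, lies in $\{0\le z\le\pi/2\}$, and has $A\ge0$ and $\nu_z\ge-1/2$. Double it if it has boundary.

By the theorems of Sacksteder \cite{Sac60} and Hartman--Nirenberg \cite{HN59}, a complete hypersurface with $A\ge0$ either bounds a convex set or is a cylinder over a locally convex plane curve. In the second case the rulings are horizontal, and $\nu_z\ge-1/2$ limits the total turning of the undoubled curve to $4\pi/3$. Each of its ends either meets $\{z=0\}$ orthogonally or is asymptotically horizontal. So this cylinder also bounds a convex set. A non-flat convex hypersurface in a slab has normals arbitrarily close to $-e_z$. Hence each pointed limit is either a static horizontal hyperplane, or half of a symmetric convex ancient flow.

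By Lemma \ref{lem:speed}, the bases of the latter exhaust $\R^n$ as $t\to-\infty$. Thus every pointed limit meets the vertical axis at all very negative times. By Lemmas \ref{lem:speed} and \ref{lem:sheet}, at such times the dilated films have only one sheet near the axis, and its height tends to $\pi/2$ as $t\to-\infty$. So there is exactly one pointed limit, it has multiplicity one, and its double sweeps out $\{|z|<\pi/2\}$.
\end{proof}

\begin{remark}\label{rem:continuation}
Suppose $D_t\subset B_6$. The projection of a symmetric convex set is its slice at $z=0$. Since $K_t$ is connected, Proposition \ref{prop:blowup} shows that $K_t$ lies over the $\eps$-neighborhood of $D_t$. So any sequence of points of $\Sigma_t$ has a subsequence of one of two kinds. Either it stays within a bounded multiple of $\eps$ of the boundary, and Proposition \ref{prop:blowup} applies; or, by Lemma \ref{lem:sheet}, the dilated flows converge to a single static hyperplane lying strictly above the barrier.

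It follows that $\nu_z\ge-o(1)$. It also follows that $\Sigma_t$ is uniformly embedded at scale $\eps$, and approaches the barrier only near $\partial\Sigma_t$. To continue a film in time, we therefore only have to improve the bound on $H$ in (F3), and it suffices to do so on blow-ups.
\end{remark}

\section{Motion of the free boundary}

We first prove an approximate form of Huygens' principle.

\begin{lemma}\label{lem:huygens}
Let $x\in B_4$ and $\eps\le\rho\le j^8\eps$. Then
\[
U(x)-\min_{B(x,\rho)}U\le\lambda(x)\rho+C\eps\sqrt{\eps\rho}.
\]
If $x$ is swept, then also
\[
U(x)-\min_{B(x,\rho)}U\ge\lambda(x)\rho-C\eps\sqrt{\eps\rho}.
\]
\end{lemma}

\begin{proof}
Let the minimum be attained at $x'$. Translate and rescale so that $U(x')=0$, $b(x)=0$ and $\lambda(x)=1$, and let $P$ be the rescaled value of $\rho$. By Lemma \ref{lem:speed} we may assume that $P$ is large. Put $\eta=1/P$. Since $P\le\Lambda j^8$ and $r=j^{-20}$, on $B(x,10P)$ we have
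\begin{equation}\label{eqn:flat}
|b|\le\eta,\qquad|Db|\le\eta/2,\qquad|h-\pi/2|\le\eta .
\end{equation}

We use $f^+$ with $z$ replaced by $z+3\eta$, and $f^-$ with $z$ replaced by $z-3\eta$. For $1/2\le\mu\le2$, both then have negative derivative along the upward normal of the barrier, by \eqref{eqn:flat}. This normal is the inward conormal of $\Sigma_t$. So neither function can attain a minimum over $\Sigma_t$ at a boundary point, and we can use \eqref{eqn:comparison} as if there were no boundary.

For the first inequality we may assume that $x'$ is swept. By Proposition \ref{prop:blowup} and convexity, there is a point $x_0$ with $|x_0-x'|\le6n$ such that, at time $0$, no point of the film lies over $B(x_0,5n)$. Center $f^+$ at $x_0$ and take $(\mu,R,\gamma)=(2,4n,1/4)$. At heights allowed by \eqref{eqn:flat}, the set $\{f^+\le0\}$ initially lies over $B(x_0,5n)$. Hence at time $4\sqrt P$ no point of the film lies over $B(x_0,\sqrt P)$. Restart the comparison at this time, with
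\[
(\mu,R,\gamma)=\big(1+10\eta,\ \sqrt P/2,\ 1-3n/\sqrt P\big).
\]
This is permitted, since the new hole initially has radius at most $\sqrt P/2+C\log P$ at the relevant heights. The hole reaches $x$ by time $P+C\sqrt P$, unless the final time comes first. In either case $U(x)\le P+C\sqrt P$.

For the second inequality, note that at time $0$ the base of the film contains $B(x,P)$. By Lemma \ref{lem:sheet}, over $B(x,P-\sqrt P)$ the film then reaches height $\pi/2-2\eta$. Center $f^-$ at $x$ and take
\[
(\mu,R,\gamma)=\big(1-10\eta,\ P,\ 1/\mu+2n/\sqrt P\big).
\]
The part of $\{f^-\le0\}$ above the barrier starts inside the film, and so stays inside. It contains $(x,0)$ until time $P-C\sqrt P$. Since $x$ is swept, $U(x)\ge P-C\sqrt P$.
\end{proof}

We apply Lemma \ref{lem:huygens} over longer distances by taking steps of length between $j^8\eps/2$ and $j^8\eps$. The first inequality is summed along a straight segment, and the second along a chain of successive minimum points. The relative error is $O(j^{-4})$.

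The next proposition connects the scales $a$ and $\eps$.

\begin{proposition}\label{prop:eikonal}
Take a sequence of $(j,\Lambda)$-films with $j\to\infty$ and $|D\lambda|\le L\eps/a$ for a fixed $L$. Let $x_j\in B_3$ be swept. Pass to a subsequence so that
\[
\frac{\lambda(x_j+ay)}\eps\to\sigma(y),\qquad\frac{U(x_j+ay)-U(x_j)}{\eps a}\to u(y),\qquad\frac{t_*-U(x_j)}{\eps a}\to\tau\in[0,\infty].
\]
\begin{enumerate}
\item We have $|Du|\le\sigma$ almost everywhere, and $u$ is a viscosity solution of $|Du|=\sigma$ in $\{u<\tau\}$.
\item Let $\Xi$ be the closure of the set of unit vectors $\xi$ such that
\[
u(\rho\xi)\le-\sigma(0)\rho+o(\rho)\qquad\text{as }\rho\downarrow0 .
\]
Then $\Xi\neq\emptyset$, and every blow-up at $x_j$ satisfies \eqref{eqn:ray} for each $x$ with $\psi(x)\ge0$ and some $\xi=\xi(x)\in\Xi$. The constant $C_0$ depends only on $n$ and $\Lambda$. Moreover $D_xv\in\conv\Xi$.
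\end{enumerate}
\end{proposition}

\begin{proof}
Put $E(\rho)=(\eps/\rho)^{1/2}+j^{-4}+L\rho/a$. Iterating Lemma \ref{lem:huygens} gives, for $x$ within $O(a)$ of $x_j$ and $\eps\le\rho\le10a$,
\begin{equation}\label{eqn:huygens}
U(x)-\min_{B(x,\rho)}U=\lambda(x)\rho+O(\eps\rho E(\rho)).
\end{equation}
Here the upper bound holds for all $x$, and the lower bound for swept $x$. In the limit, $u(y)-\min_{B(y,\rho)}u=\sigma(y)\rho+O(\rho^2)$ where $u(y)<\tau$, and the upper bound holds everywhere. This proves (1).

Now let $x$ be swept. Put $\rho_k=2^k\eps$ and $x^0=x$. For as long as $\rho_k\le2a$, let $x^{k+1}=x^k+\rho_k\xi_k$ minimize $U$ on $B(x^k,\rho_k)$. These points are swept, and there are at most $2j$ of them. Apply \eqref{eqn:huygens} to two consecutive steps, and its upper bound to the segment from $x^k$ to $x^{k+2}$. We get
\[
|\xi_k+2\xi_{k+1}|\ge3-CE(\rho_k).
\]
Since $|\xi_k|,|\xi_{k+1}|\le1$, it follows that
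\[
1-|\xi_k|\le CE(\rho_k),\qquad|\xi_{k+1}-\xi_k|\le CE(\rho_k)^{1/2}.
\]
Let $\xi$ be the direction of $\xi_k$ at an index where $\rho_k$ is comparable to $\sqrt{\eps a}$. Summing from this index in both directions, we find that $|\xi_k-\xi|\le C\bar E(\rho_k)$ for every $k$, where
\[
\bar E(\rho)=(\eps/\rho)^{1/4}+1/j+(L\rho/a)^{1/2}.
\]
Therefore $x^k=x+\rho_k\xi+O(\rho_k\bar E(\rho_k))$ and $U(x^k)\le U(x)-\lambda(x)\rho_k+C\eps\rho_k\bar E(\rho_k)$. The upper bound in \eqref{eqn:huygens} fills in the intermediate radii:
\begin{equation}\label{eqn:all-scales}
U(x+\rho\xi)\le U(x)-\lambda(x)\rho+C\eps\rho\bar E(\rho)\qquad\text{for }\eps\le\rho\le a .
\end{equation}

Consider a blow-up at $x_j$. Apply \eqref{eqn:all-scales} at swept points which converge, after dilation, to a given point of $\{\psi\ge0\}$, and let $\xi$ subconverge. Taking the limit at scale $a$ shows that $\xi\in\Xi$. Taking the limit at scale $\eps$ gives \eqref{eqn:ray}, with a constant independent of $L$. Finally, Lemma \ref{lem:huygens} gives $\psi_\infty(w)\le|w|$, so $|D\psi|\le1$ by convexity. Lemma \ref{lem:gradient} now applies.
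\end{proof}

\begin{remark}\label{rem:liouville}
We will use the following Liouville property. Write $y=(s,y')$. Suppose that on $\{u<\tau\}$ the Lipschitz function $u$ solves $|Du|=k$ for a constant $k>0$, and that $u-ks$ is bounded there. Then $u-ks$ is constant there. Indeed, from each point there issues a ray along which $u$ decreases at rate $k$, and by boundedness it points in the direction $-\partial_s$. So $\partial_su=k$, and $|Du|\le k$ forces the other derivatives to vanish.
\end{remark}

\section{Controlling $H$ and building the barrier}

We construct times $t_j$, barriers $b_j$, and graphical flows $h_j$ starting at time $t_j$. In the notation for scales the suppressed index is still $j$.

\begin{definition}
Condition $I(j,\Lambda)$ is the following.
\begin{enumerate}
\item The flow on $[0,t_j]$ is a $(j,\Lambda)$-film with $b=b_{j-1}$, $h=h_{j-1}$, $\lambda\equiv4\eps$ and $t_-=t_{j-1}$. Also $t_j-t_{j-1}\le5\eps\ell$.
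\item On $B_9$ we have $b_{j-1}=h_{j-1}(\cdot,t_{j-1})-2\pi\eps$.
\item For $t_j-\eps\ell\le t\le t_j$,
\[
B\Big(0,r+\frac{t_j-t}{4\eps}-a\Big)\subset D_t\subset B\Big(0,r+\frac{t_j-t}{4\eps}+a\Big).
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:start}
Let $t_{J-1}=0$, $b_{J-1}=b_0$, and $h_{J-1}(\cdot,0)=b_0+2\pi\eps_J$. If $J$ is large, then $I(J,10)$ holds for some $t_J$.
\end{lemma}

\begin{proof}
The flow is rotationally symmetric, and $D_t$ is a ball. It is a $(J,10)$-film for as long as it is embedded, stays outside the sphere, and satisfies (F3), with $t\le5\eps\ell$. While $D_t$ has radius at least $r$, every blow-up is the product of $\R^{n-1}$ with a noncompact convex ancient curve flow. So it is a Grim hyperplane of width $\pi$ \cite{BLT20a}, and $H\le(1+o(1))/4\eps$. By Remark \ref{rem:continuation} and Lemma \ref{lem:huygens}, the film continues until $D_t$ has radius $r$, at a time $t_J=(2+o(1))\eps\ell$. Condition (3) follows from Lemma \ref{lem:huygens}, because $j^{-4}\ell=o(a)$.
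\end{proof}

Next we describe the lenses, in coordinates $y=(s,y')\in\R\times\R^{n-1}$. A \emph{profile of angle $\alpha\in[0,\pi/2)$} is a function $g\in C_c^\infty(\R^{n-1})$ with $0\le g\le1/4$ and $|Dg|\le\tan\alpha$. Let $d$ be the signed distance to
\[
\Gamma=\{s+g(y')=10\},
\]
taken positive for large $s$. Choose $\delta<1/10$ so that $d$ is smooth where $|d|\le3\delta$. Let $\zeta$ be a smooth nondecreasing function with $\zeta=0$ on $(-\infty,0]$, $\zeta=1$ on $[1,\infty)$, and $\zeta'\le2$. Define
\[
F=s+\zeta(s-8)\,g+\zeta\Big(2+\frac{s+g-10}\delta\Big)(d+10-s-g),
\]
and let $\sigma_g=|DF|$ on $\{s+g\le10\}$ and $\sigma_g=1$ elsewhere.

Near and beyond $\Gamma$ we have $F=d+10$. So $\sigma_g$ is smooth, it equals $1$ outside a compact subset of $\{8\le s\le10\}$, and $F$ is a viscosity solution of $|DF|=\sigma_g$. Near $\Gamma$ we have $\partial_sd\ge\cos\alpha$, and where $-2\delta\le s+g-10\le0$ we have $0\le d+10-s-g\le2\delta$. Differentiating $F$, we obtain
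\begin{equation}\label{eqn:lens}
\cos\alpha\le\sigma_g\le9\sec\alpha,\qquad s\le F\le s+1/4 .
\end{equation}
For a compact family of profiles we use a common $\delta$.

Now suppose $I(j,\Lambda)$ holds, and let $g$ be a profile of angle $\alpha$, where $\Lambda\ge10\sec\alpha$. Fix once and for all a unit vector $e\in\R^n$. For $x\in\R^n$ put $s=(r-|x|)/a$. Where $x\cdot e\ge0$, let $y'$ be the component of $x/a$ orthogonal to $e$. This makes $\sigma_g(s,y')$ a function of $x$, which we extend evenly.

To correct the position of the front, define
\[
q(\omega)=2+\frac{U((r+2a)\omega)-t_j}{4\eps a},\qquad\omega\in S^{n-1}.
\]
By $I(j,\Lambda)$ we have $|q|\le1$, and $q$ is even by uniqueness of the flow. Let $\bar q$ be its mollification at angular scale $a/r$. Put $\sigma_*(s)=4-3\zeta(s-4)$ and $c_*=\int_0^\infty(\sigma_*-1)$. Define
\[
\lambda_j=\eps\Big(\sigma_*\big(s+\tfrac43\bar q(x/|x|)\big)+\sigma_g-1\Big),\qquad t_{j+1}=t_j+\eps(\ell+c_*a).
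\]
Thus $\lambda_j=4\eps$ for $s\le8/3$, and $\lambda_j=\eps$ for $s\ge10$.

By Lemma \ref{lem:sheet}, over $\{s\ge3/2\}$ the surface $\Sigma_{t_j}$ is the graph of a function $w$. Let $\chi=\zeta(2s-4)$, and define
\begin{align*}
h_j(\cdot,t_j)&=\chi w+(1-\chi)h_{j-1}(\cdot,t_j),\\
b_j&=\chi\big(h_j(\cdot,t_j)-\pi\lambda_j/2\big)+(1-\chi)b_{j-1}.
\end{align*}
Let $h_j$ evolve by graphical mean curvature flow. The barrier has changed only underneath the film, and it remains below $w$. So \emph{the flow on $[0,t_j]$ is unaffected}. We continue it using the barrier $b_j$, and call this \emph{step $j$ with profile $g$}.

\begin{lemma}\label{lem:smooth}
For each $k$ there is a constant $C_k=C(n,k)$ such that, at every step,
\[
\|h_j(\cdot,t)-b_0\|_{C^k}\le C_k\eps_J\quad(t_j\le t\le\eps_J),\qquad
\|b_j-b_{j-1}\|_{C^k}\le C_k\|\sigma_g\|_{C^k}\,\eps a^{-k}.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:sheet} with $d=a/2$. Over $\{s\ge3/2\}$ and during $[t_j-\eps^2,t_j]$, the flow is a graph of slope at most $1$, and lies within $\exp(-\eps^{-1/2})$ of $h_{j-1}$. The difference of two such solutions solves a linear parabolic equation. Interior estimates on cylinders of radius $\eps$ give
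\begin{equation}\label{eqn:jump}
\|h_j(\cdot,t_j)-h_{j-1}(\cdot,t_j)\|_{C^k}\le C(n,k)\,\eps^2 .
\end{equation}
For periodic solutions, the usual energy estimate gives $\frac d{dt}\|h\|_{H^k}\le C\|h\|_{H^k}$, where $C$ depends only on $n$, $k$ and $\|h\|_{C^2}$. The jumps \eqref{eqn:jump} are summable. So for $J$ large, a continuity argument bounds every Sobolev norm of every $h_j$, independently of $j$ and $J$. This proves the first estimate. The second follows from \eqref{eqn:jump} and
\begin{equation}\label{eqn:increment}
b_j-b_{j-1}=\chi\big(h_j(\cdot,t_j)-h_{j-1}(\cdot,t_{j-1})\big)-\tfrac\pi2(\lambda_j-4\eps),
\end{equation}
since $t_j-t_{j-1}\le5\eps\ell$.
\end{proof}

At step $j$ we will only use profiles with $\|\sigma_g\|_{C^{10}}\le j$. If $J$ is large, Lemma \ref{lem:smooth} then shows that the $C^{10}$ bounds in (F1) are never lost.

\begin{proposition}\label{prop:step}
Fix a compact family of profiles of angle $\alpha$, and let $\Lambda\ge10\sec\alpha$. Suppose $I(j,\Lambda)$ holds and $j$ is sufficiently large. Then step $j$, with any profile in the family, continues the flow up to time $t_{j+1}$, and $I(j+1,\Lambda)$ holds. Moreover
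\begin{equation}\label{eqn:H-bound}
H\le(\sec\alpha+o(1))/\eps_j\qquad\text{on }[t_j,t_{j+1}].
\end{equation}
The required size of $j$ and the term $o(1)$ do not depend on the earlier steps.
\end{proposition}

\begin{proof}
Let $t_*\in[t_j,t_{j+1}]$ be any time up to which the flow is smooth and embedded, stays outside the barrier, and satisfies (F3). We claim that it is a $(j,\Lambda)$-film, with $b=b_j$, $\lambda=\lambda_j$, $h=h_{j-1}$ and $t_-=t_{j-1}$. Indeed, by \eqref{eqn:increment} we have $h-b-\pi\lambda/2=O(\eps\ell)$ on $B_9$, and together with \eqref{eqn:lens} this gives (F2). The free boundary stays strictly below the graph of $h$, so the maximum principle gives (F4). Also $|D\lambda|\le L\eps/a$, where $L$ depends only on the family.

Take any sequence of such films with $j\to\infty$, and points $x_j$ with $s(x_j)\ge-1$. We identify the limit of $U$ at scale $a$, passing to subsequences as needed.

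\emph{Case 1: $s(x_j)$ is bounded.} Use coordinates $(s,y')$ at scale $a$, centered at $rx_j/|x_j|$, and let $u$ be the limit of $(U-t_j)/\eps a$. Let $\tau$ be the limit of $(t_*-t_j)/\eps a$. Proposition \ref{prop:eikonal}, applied at nearby swept points, gives the equation for $u$. By $I(j,\Lambda)$, on $\{u<0\}$ we have $\sigma=4$ and $|u-4s|\le4$. By Remark \ref{rem:liouville}, $u=4(s+q_0)$ on this set, for a constant $q_0\in[-1,1]$. Hence $q$ and $\bar q$ converge to $q_0$ locally in $y'$, and
\[
\sigma=\sigma_*(s+\tfrac43q_0)+\sigma_g-1 .
\]
Here $g$ is a member of the family up to translation and reflection, or is zero. The viscosity solution is the weighted distance from $\{s\le-q_0\}$. Therefore $u=\min(\tau,u_*)$, where
\[
u_*=\int_{-q_0}^s\sigma_*(s'+\tfrac43q_0)\,ds'+F-s .
\]
The factor $4/3$ was chosen so that $q_0$ cancels:
\begin{equation}\label{eqn:u-star}
u_*=c_*+F\qquad\text{for }s\ge7 .
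\end{equation}

Suppose $x_j$ is swept, and consider a blow-up there. If the limit point lies on or before $\Gamma$, then $u_*$ is differentiable at it, so the set $\Xi$ in Proposition \ref{prop:eikonal} is a single point. Then $|Dv|\ge1$, while $\lambda(x_j)\ge\eps\cos\alpha$. If the limit point lies beyond $\Gamma$, then $\Xi$ consists of directions to nearest points of $\Gamma$. These are normal to $\Gamma$, so they make an angle at most $\alpha$ with $-\partial_s$. Then $|Dv|\ge\cos\alpha$, while $\lambda(x_j)=\eps$. In both cases the limit of $\eps H$ is at most $\sec\alpha$ on the whole blow-up.

By \eqref{eqn:u-star} and \eqref{eqn:lens}, on the sphere $\{s=11\}$ the quantity $(U-t_j)/\eps a-c_*-s$ is at most $1/4+o(1)$, and at swept points it is at least $-o(1)$. Inside this sphere $\lambda=\eps$. Iterating Lemma \ref{lem:huygens} over distances $O(\ell)$ produces errors $O(\eps\ell j^{-4})=o(\eps a)$. We conclude that
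\begin{equation}\label{eqn:position}
|U(x)-t_j-\eps a(c_*+s(x))|\le\eps a/2\qquad\text{for swept $x$ with }s(x)\ge11 .
\end{equation}

\emph{Case 2: $x_j$ is swept and $s(x_j)\to\infty$.} Now $\sigma\equiv1$. By \eqref{eqn:position} and Remark \ref{rem:liouville}, the limit $u$ in Proposition \ref{prop:eikonal} is affine on $\{u<\tau\}$. So $\Xi$ is a single point, and the limit of $\eps H$ is at most $1$ on every blow-up.

By Remark \ref{rem:continuation}, the two cases prove \eqref{eqn:H-bound} on $[t_j,t_*]$. This strictly improves (F3). By the same remark, and the extension theorem of \cite{Sta96b}, we may take $t_*=t_{j+1}$.

It remains to check $I(j+1,\Lambda)$. Part (2) holds by the definition of $b_j$. Part (3) follows from \eqref{eqn:position}, since $a_j/2\le a_{j+1}$. For part (1), the surface $\Sigma_{t_j}$ lies below the graph of $h_j(\cdot,t_j)$, and coincides with it where $\chi=1$. By \eqref{eqn:jump} and the maximum principle, $h_j>b_j$ on $D_t$ for $t\in[t_j,t_{j+1}]$. So the flow stays below the graph of $h_j$, which gives (F4). Condition (F2) follows from part (2) and the bound on $\partial_th_j$.
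\end{proof}

\section{Prescribing the limit flows}

We now choose the profiles. To see several given directions in one blow-up, we need the corresponding pieces of the front to arrive at a point within time $O(\eps^2)$ of each other. This is far finer than the accuracy of our estimates, so we arrange it by a topological argument. Recall the lemma of Knaster--Kuratowski--Mazurkiewicz \cite{KKM29}. If $Z_1,\dots,Z_N$ are closed subsets of a simplex with $N$ vertices, and the face spanned by each set $I$ of vertices is covered by $\{Z_k\}_{k\in I}$, then all the $Z_k$ have a common point.

Put $s_*=10-1/8$ and $x_j^*=(r_j-s_*a_j)e$.

\begin{lemma}\label{lem:corner}
Let $0<\alpha<\pi/2$, $\Lambda=10\sec\alpha$ and $m\ge1$. Let $\Xi=\{\xi_1,\dots,\xi_N\}$ be a finite subset of $\{\xi\in S^{n-1}:\xi\cdot e\ge\cos\alpha\}$. There is a compact family of profiles of angle $\alpha$ with the following properties.
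\begin{enumerate}
\item For steps with profiles in this family, every blow-up at $x_j^*$ satisfies $D_xv\in\conv\Xi$.
\item If $I(j,\Lambda)$ holds and $j$ is large, then for some profile in the family
\begin{equation}\label{eqn:present}
U(x_j^*+\eps\rho\xi_k)\le U(x_j^*)-\eps^2\big(\rho-(C_0+1)\rho^{3/4}\big)\qquad\text{for }1\le\rho\le m
\end{equation}
holds for every $k$. Here $C_0=C_0(n,\Lambda)$ is the constant of Proposition \ref{prop:eikonal}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho=\frac1{16}\cos\alpha$, and let $\beta>0$ be small. For $\theta$ in the simplex $\{\theta_k\ge0,\ \sum\theta_k=1\}$ and $y'\in e^\perp$, define
\[
\phi_\theta(y')=\max\Big\{\max_k\frac{\xi_k\cdot y'-\varrho+\beta\theta_k}{\xi_k\cdot e},\ \ |y'|\tan\alpha-\frac18\Big\}.
\]
Let $g_\theta$ be the mollification of $(1/8-\phi_\theta)_+$ by an even kernel at a small fixed scale. This is a profile of angle $\alpha$, depending continuously on $\theta$.

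Before mollification, $\Gamma$ consists of $N$ flat facets, part of a round cone, and part of the plane $\{s=10\}$. The hyperplane of the $k$-th facet is at distance $\varrho-\beta\theta_k$ from $(s_*,0)$, in the direction corresponding to $\xi_k$. The cone and the plane are at distance at least $2\varrho$. For small $\beta$, the foot of each perpendicular lies in the interior of its facet, and is not affected by the mollification. So the directions from $(s_*,0)$ to its nearest points in $\Gamma$ are exactly those $\xi_k$ for which $\theta_k$ is maximal. Note that $x_j^*$ is swept during step $j$, and $\lambda_j(x_j^*)=\eps$. Part (1) follows from \eqref{eqn:u-star} and Proposition \ref{prop:eikonal}.

Let $Z_k$ be the set of $\theta$ for which \eqref{eqn:present} holds with index $k$. By Proposition \ref{prop:step}, the flows for all $\theta$ are smooth up to time $t_{j+1}$. They depend continuously on $\theta$, so $Z_k$ is closed.

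Suppose the covering condition fails for a sequence $j\to\infty$. Then there are a set $I$ and points $\theta^j\to\theta$, in the face spanned by $I$, such that $\theta^j\notin Z_k$ for all $k\in I$. By Proposition \ref{prop:eikonal}, a blow-up at $x_j^*$ satisfies \eqref{eqn:ray} at $x=0$, with some $\xi_k$ for which $\theta_k$ is maximal. Then $\theta_k>0$, so $k\in I$. But \eqref{eqn:ray} implies $\theta^j\in Z_k$ for large $j$, a contradiction. So for large $j$ the sets $Z_k$ have a common point, which proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a sequence of pairs $(\alpha_m,\Xi_m)$ as in Lemma \ref{lem:corner}, with the following density property. Whenever $0\le\alpha<\pi/2$ and $\Xi$ is a nonempty closed subset of the cap $\{\xi\cdot e\ge\cos\alpha\}$, some subsequence converges to $(\alpha,\Xi)$. Put $\Lambda_m=10\sec\alpha_m$ and $\Lambda_0=10$. Choose $k_0\ge10$ so that the given neighborhood of the sphere contains a $C^{k_0}$ neighborhood.

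\emph{The flow.} Take $J$ large, and start from Lemma \ref{lem:start}. We use the zero profile at every step, except along a rapidly increasing sequence $j_1<j_2<\cdots$. At step $j_m$ we use the profile given by Lemma \ref{lem:corner}(2) for $(\alpha_m,\Xi_m,m)$.

Suppose step $j_{m-1}$ has been made. By Proposition \ref{prop:step} with $\Lambda=\Lambda_{m-1}$, we can go on indefinitely with the zero profile. During such a step $i$ we have $H\le3/(2\eps_i)$. In particular $I(j,10)$, and hence $I(j,\Lambda_m)$, holds for all large $j$. Choose $j_m$ so large that Lemma \ref{lem:corner} applies, that the preceding statements hold with $\Lambda_m$ at all later steps, and that the following are true.
\begin{itemize}
\item[(a)] The profile $g$ used at step $j_m$ satisfies $\|\sigma_g\|_{C^{k_0+m}}\le j_m$.
\item[(b)] On the parabolic ball of radius $m$, the dilation of the flow by $1/\eps_{j_m}$ at $x_{j_m}^*$ is $1/m$-close in $C^2$ to half of a slab solution with $D_xv\in\conv\Xi_m$.
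\item[(c)] With $j=j_m$ and $T_m=t_{j+1}$,
\[
\max_{t\le T_m}\max_{\Sigma_t}H^2\,(T_m-t)\le(1+1/m)\sec^2\alpha_m\ \ell_j/\eps_j .
\]
\end{itemize}
Condition (b) follows from Lemma \ref{lem:corner}(1). For (c), the times in step $j$ are handled by \eqref{eqn:H-bound}. The times up to the end of step $j_{m-1}$, or up to $t_J$ if $m=1$, contribute a fixed constant. During a step $i$ in between, we have $T_m-t\le\frac75\eps_i\ell_i$, and so
\[
H^2(T_m-t)\le\tfrac{63}{20}\,\ell_i/\eps_i\le\ell_j/\eps_j .
\]
Here we used that the ratio of consecutive terms $\ell_i/\eps_i$ is close to $4$ when $J$ is large.

By (a) and Lemma \ref{lem:smooth}, the functions $b_j$ converge in $C^\infty$ to a function $b$. If $J$ is large, $S=S_b$ lies in the given neighborhood. The flow is defined on $[0,T)$, where $T=\lim t_j$. It is smooth and embedded, and has free boundary in $S$.

Its interior lies strictly above $S$. Over $x\ne0$ this holds because $b_j(x)$ is eventually constant. Over $x=0$ the height of $\Sigma_t$ is strictly decreasing, and tends to $b(0)$. By $I(j,\Lambda)$ and Remark \ref{rem:continuation}, $\Sigma_t$ converges to the point $(0,b(0))$. Finally, by Lemma \ref{lem:speed}, $\max H^2(T-t)\ge c\ell_j/\eps_j$ at $t=t_j$ whenever $I(j,10)$ holds. So the singularity is of type II.

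\emph{The limit flows.} Let $\Xi$ be as in the theorem. After a rotation, it lies in a cap $\{\xi\cdot e\ge\cos\alpha\}$ with $\alpha<\pi/2$; for part (2) we use the given $\alpha$. Pass to a subsequence with $(\alpha_m,\Xi_m)\to(\alpha,\Xi)$. Along it $\Lambda_m$ is bounded, so Proposition \ref{prop:blowup} gives a blow-up at $x_{j_m}^*$. This is a limit flow. It is eternal, because
\begin{equation}\label{eqn:remaining}
T_m-U(x_{j_m}^*)=(1+o(1))\,\eps_{j_m}\ell_{j_m}.
\end{equation}
By (b) it satisfies $D_xv\in\conv\Xi$, so $\psi_\infty\le m_\Xi$. By \eqref{eqn:present},
\[
\psi(\rho\xi)\ge\rho-C\rho^{3/4}\qquad\text{for all $\xi\in\Xi$ and }\rho\ge1 .
\]
Thus $\psi_\infty$ is the support function of a closed convex subset of $\conv\Xi$, and $\psi_\infty(\xi)=1$ for every $\xi\in\Xi$. This subset lies in the unit ball, so it contains every $\xi\in\Xi$. Therefore $\psi_\infty=m_\Xi$, and the squash-down is $\Pi(\Xi)$. This proves (1).

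In the situation of (2), $D_xv\in\conv\Xi$ gives $D_ev\equiv\cos\alpha$. So the limit translates with velocity $-e\sec\alpha$. Since $e\cos\alpha$ lies in the relative interior of $\conv\Xi$, the convex function $\psi(x)-x\cdot e\cos\alpha$ is constant along a linear subspace and proper on its orthogonal complement. It therefore has a minimum point. There $Dv=e\cos\alpha$, and $H=\sec\alpha$.

Move the base points so that they converge to this point after dilation. This shifts the times by $O(\eps_{j_m}^2)$. By \eqref{eqn:remaining} and (c), the new base points satisfy \eqref{eqn:hamilton}. So the limit, scaled to have unit speed, is a type-II limit flow.
\end{proof}

\section{Limit flows when $n=2$}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
We use the classification of complete translating graphs in $\R^3$ \cite{HIMW19}, which builds on \cite{Wan11,SX20}; see also \cite{BLT20b}. A non-flat convex translator of unit speed is the bowl, a possibly tilted Grim plane, or a $\Delta$-wing. As flows, tilted Grim planes are rescaled Grim planes. For each width greater than $\pi$ there is exactly one $\Delta$-wing, up to rigid motions. As the width tends to infinity, the $\Delta$-wings, centered at their tips, converge to the bowl.

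Take the flow of Theorem \ref{thm:main} with $n=2$. For $0\le\alpha<\pi/2$, let $\Xi$ consist of the unit vectors making angle $\alpha$ with $e$. Part (2) of that theorem gives a type-II limit flow which, at unit speed, sweeps out a slab of width $\pi\sec\alpha$. If $\alpha=0$, it is the Grim plane. If $\alpha>0$, its squash-down contains no line, so it is the $\Delta$-wing of width $\pi\sec\alpha$. This gives every $\Delta$-wing, based at its tip.

By a diagonal argument in \eqref{eqn:hamilton}, a smooth limit of type-II limit flows is again a type-II limit flow. Letting $\alpha\to\pi/2$, we obtain the bowl.
\end{proof}

\end{document}
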